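\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\renewcommand{\epsilon}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\sym}{\operatorname{sym}}
\newcommand{\Id}{\operatorname{Id}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{$C^r$ isometric embeddings and the Radon--Hurwitz number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider an $n$-dimensional ball with a $C^r$ metric, where $n\geq3$ and $r>2$ is not an integer. We prove that the least codimension in which the $h$-principle holds for $C^r$ isometric embeddings is $\frac12n(n+1)-\rho(n/2)-1$, where $\rho$ is the Radon--Hurwitz number. For $n=4,8,16$ we determine it only up to one. We also prove the $h$-principle in the class $C^{1+r/2-\epsilon}$ in codimension $\frac12n(n-1)+1$.
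\end{abstract}

\maketitle

\section{Introduction}

J. F. Nash proved two theorems on isometric embeddings. The first one, completed by N. Kuiper, approximates any short embedding by $C^1$ isometric embeddings in any positive codimension (cf. \cite{N1,Ku}). The second one produces embeddings as regular as the metric, in very large codimension (cf. \cite{N2}). H. Jacobowitz extended it to the H\"older classes $C^r$ with $r>2$, and A. K\"all\'en obtained $C^{1+r/2-\epsilon}$ embeddings for $r<2$ (cf. \cite{J,Ka}). For smooth metrics, the work of M. Gromov and M. G\"unther brought the codimension down to $\frac12n(n+1)+\max\{n,5\}$ (cf. \cite{Gr,Gu1,Gu2}). Above $C^2$ these theorems rely on \emph{free} maps, that is, maps whose first and second derivatives are linearly independent. No free map exists in codimension less than $\frac12n(n+1)$.

In codimension exactly $\frac12n(n+1)$, the main theorem of \'A. D. Mart\'inez \cite{M} approximates short embeddings of a ball with a smooth metric by $C^{1,\alpha}$ isometric embeddings, for any $\alpha<1$. The same regularity has since been reached for immersions in codimension $\frac12n(n-1)+1$. This is due to Lewicka \cite{L} for $n=2$. In general it follows from the work of Cao, Hirsch, Inauen and Lewicka \cite{CHIL} on the Monge--Amp\`ere system and the transfer principle of Inauen and Lewicka \cite{IL}. All these constructions stop short of $C^2$, however smooth the metric is.

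We show that the embedding can be as regular as the metric in a codimension smaller than that of \cite{M}, and we find the codimension at which this ceases to be true. For $l=2^{4a+b}l'$ with $l'$ odd and $0\leq b\leq3$, the Radon--Hurwitz number is $\rho(l)=8a+2^b$. We put $\rho(l)=0$ if $l$ is not an integer, and
\[k_n=\tfrac12n(n+1)-\rho(n/2)-1 .\]
We denote by $B^n$ the closed unit ball and by $h^\sharp e$ the metric induced by a map $h$. The map is \emph{short} if $h^\sharp e\leq g$.

\begin{theorem}\label{first}
Let $n\geq3$ and let $r\in(2,\infty)$ be a non-integer.
\begin{itemize}
\item[(i)] Let $k\geq k_n$, or $k\geq k_n+1$ if $n\in\{4,8,16\}$. Let $g$ be a $C^r$ metric and $h:(B^n,g)\to\R^{n+k}$ a smooth short embedding. For every $\epsilon>0$ there is a $C^r$ isometric embedding $f:(B^n,g)\to\R^{n+k}$ with $\|f-h\|_0\leq\epsilon$.
\item[(ii)] There is a $C^r$ metric on $B^n$ such that no nonempty open subset has a $C^r$ isometric immersion into $\R^{n+k}$ with $k<k_n$.
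\end{itemize}
\end{theorem}

For instance, the optimal target for three dimensional balls is $\R^8$. Below the threshold some regularity must be lost. Our second result bounds the loss down to the codimension of \cite{L,CHIL,IL}, and removes the restriction $\alpha<1$ from those papers in the case of the ball.

\begin{theorem}\label{second}
Let $n\geq2$, $k\geq\frac12n(n-1)+1$ and $2<r\leq\infty$. Let $g$ be a $C^r$ metric and $h:(B^n,g)\to\R^{n+k}$ a smooth short embedding. For every $\epsilon>0$ and $r'<1+r/2$ there is a $C^{r'}$ isometric embedding $f$ with $\|f-h\|_0\leq\epsilon$. If $r=\infty$, then $f$ can be taken $C^\infty$.
\end{theorem}

Some questions remain open here. We do not decide the case $k=k_n$ for $n=4,8,16$, and we do not claim that the exponent $1+r/2$ is optimal. For $r=\infty$ the codimension in Theorem \ref{second} is within one of the optimal value, because a generic smooth metric has no smooth isometric immersion in codimension less than $\frac12n(n-1)$ (cf. \cite{GR}).

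The proofs borrow several ideas. We use Nash's spirals, G\"unther's treatment of the quadratic term \cite{Gu1}, and the symbol of the linearized equation as studied by Bryant, Griffiths and Yang \cite{BGY}. The number $\rho$ enters through a theorem of Adams, Lax and Phillips \cite{ALP}. Section \ref{resonant} exploits an example of Ball, Currie and Olver \cite{BCO}. The iteration in Section \ref{inductive} follows the correction by free and forced modes used in \cite{O} for smooth surfaces in $\R^4$, together with K\"all\'en's iteration. We adapt it to any dimension and to finite regularity.

\section{Main ingredients and sketch of proof}

\subsection{Notation}

Let $\Sym$ be the space of symmetric $n\times n$ matrices with its Euclidean product. We write $\xi\odot\eta=\frac12(\xi\otimes\eta+\eta\otimes\xi)$ and $\xi^2=\xi\otimes\xi$. Given an immersion $u$ and a one-form $X$, let $X^u$ be the tangent field with $X^u\cdot\partial_iu=X_i$. If $w=X^u+N$ with $N$ normal, then
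\begin{equation}\label{linear}
(u+w)^\sharp e-u^\sharp e=L_uw+dw\cdot dw,\qquad L_uw=2\sym\partial X-2w\cdot\partial^2u.
\end{equation}

The constructions depend on a large parameter $K$, and \emph{no constant depends on $K$}. We write $T=O_\mu(B)$ if $|\partial^jT|\leq C_jB\mu^j$ for all $j\geq0$. A frequency $\Lambda$ will be fixed in Proposition \ref{initial}, and H\"older norms are taken at that scale:
\[\|T\|_r=\|T(\cdot/\Lambda)\|_{C^r}.\]
Their properties are listed in the Appendix.

In the existence proofs we first contract $h$ slightly and extend the data. We may thus assume that $h$ is an embedding with $h^\sharp e<g$ near the closure of an open ball $\Omega\supset B^n$.

\subsection{Heuristics of the method}

Let $Z(x)\subset\Sym$ be the orthogonal complement of the matrices $N\cdot\partial^2u(x)$ with $N$ normal. By \eqref{linear}, the equation $L_uw=H$ reduces to $\dim Z$ first order equations for $X$. Their symbol is onto for every $\xi\neq0$ exactly when all nonzero matrices in $Z$ are invertible. In that case no derivative is lost. This is compatible with $\dim Z\leq\rho(n/2)+1$ only, which explains the value of $k_n$.

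The main task is to construct an almost isometric embedding with such a $Z$. Nested spirals give $\partial^2u\approx\kappa\sum\nu_j\,\xi_j^2$ with orthonormal normals $\nu_j$ and any directions $\xi_j$ we like. Since a spiral needs a plane, one normal is left unused. A further wave in that normal does not help, because its second derivative vanishes somewhere. We use a resonance among three waves instead. The underlying fact is that $\det(v_{xx},v_{xy},v_{yy})$, for $v:\R^2\to\R^3$, is affine along single waves but is not a null Lagrangian (cf. \cite{BCO}).

\section{The initial step}

The following proposition is common to both theorems.

\begin{proposition}\label{initial}
Let $1\leq m<k$. There is $C_0$, depending only on $g$, $h$ and $m$, with the following property. Let $\xi_1,\dots,\xi_m\in\R^n$ and let $\Theta\in\Sym$ be bounded independently of $K$. For $K$ large there are numbers $\tau,\kappa,\Lambda$ with
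\[K\leq\tau^{-1}\leq\kappa\leq\Lambda/K,\qquad\Lambda\leq K^{C_0},\qquad\kappa^2\Lambda^{-2}=K\tau,\]
and a smooth embedding $u:\overline\Omega\to\R^{n+k}$ with an orthonormal normal frame $\nu_1,\dots,\nu_k$, such that $|u-h|\leq C/K$, $|u(x)-u(y)|\geq|x-y|/C$ and
\begin{gather}
du,\ \nu_j=O_{\Lambda/K}(1),\qquad
\partial^2u=\kappa\sum_{j\leq m}\nu_j\,\xi_j^2+O_{\Lambda/K}(\kappa/K),\label{hessian}\\
u^\sharp e=\bar g-K\tau\Theta+O_{\Lambda/K}(\tau).\label{metric}
\end{gather}
Here $\bar g$ is the mollification of $g$ at scale $\tau$.
\end{proposition}

\textsc{Remark:} the derivatives of $\bar g$ of order at most two are $O_\Lambda(1)$, and $\bar g\to g$ in $C^2$ as $K\to\infty$. Moreover, for every finite $r'\leq r$,
\begin{equation}\label{gbar}
\|g-\bar g\|_{r'}\leq C(\tau+\Lambda^{-1})\leq C\tau.
\end{equation}

\textsc{Proof:} choose $\zeta_1,\dots,\zeta_I$ such that the values of $g-h^\sharp e$ on $\overline\Omega$ lie in the interior of the convex cone spanned by the $\zeta_i^2$. On that interior there are smooth positive functions $a_i$ with $T=\sum a_i(T)^2\zeta_i^2$, obtained by patching local affine choices of the coefficients. Put
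\[\epsilon_j=K^{-3^{m+1-j}},\quad\tau=\epsilon_0,\quad\lambda_0=\kappa=\tau^{-I-2},\quad\lambda_j=\lambda_{j-1}/\epsilon_j,\quad\Lambda=\lambda_{m+1}.\]
Then $\kappa^2\lambda_j^{-2}\epsilon_j=\tau$ for $0\leq j\leq m+1$, and the stated relations among the parameters hold. The metric
\[\tilde g=\bar g-K\tau\Theta-\sum_{j\leq m}\kappa^2\lambda_j^{-2}\xi_j^2\]
tends uniformly to $g$. Hence $\tilde g-h^\sharp e=\sum a_i^2\zeta_i^2$ with $a_i=O_{1/\tau}(1)$.

\emph{Nash's stage.} Let $\mu_i=\tau^{-i-1}$, and start from $h_0=h$ with any orthonormal normal frame. Suppose that $dh_{i-1}$ and its frame are $O_{\mu_{i-1}}(1)$, and set $h_i=h_{i-1}+w$ with
\[w=\mu_i^{-1}a_i\big(\cos(\mu_i\zeta_i\cdot x)\nu_1+\sin(\mu_i\zeta_i\cdot x)\nu_2\big).\]
By \eqref{linear} the metric increases by $a_i^2\zeta_i^2+O_{\mu_i}(\tau)$. The differential $dw$ is bounded, and normal up to $O(\tau)$, so the new tangent plane is a graph of bounded slope over the old one. Projecting the frame onto the new normal space and applying Gram--Schmidt gives a frame which is $O_{\mu_i}(1)$.

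The lower Lipschitz bound persists. If $|x-y|\geq\tau^{-1/2}\mu_i^{-1}$, then $|w|\leq C\tau^{1/2}|x-y|$. For closer points, $dh_{i-1}$ varies by $O(\tau^{1/2})$ along the segment. Hence the projection of $h_i(y)-h_i(x)$ onto the old tangent plane at $x$ is $dh_{i-1}(x)(y-x)+O(\tau^{1/2}|x-y|)$.

The map $u_0=h_I$ satisfies $u_0^\sharp e=\tilde g+O_\kappa(\tau)$ and $\partial^2u_0=O_\kappa(\kappa\epsilon_0)$.

\emph{Nested spirals.} Let $1\leq j\leq m$. Suppose that $du_{j-1}$ and its frame are $O_{\lambda_{j-1}}(1)$, and that
\begin{equation}\label{nested}
\partial^2u_{j-1}=\kappa\sum_{i<j}\nu_i\,\xi_i^2+O_{\lambda_{j-1}}(\kappa\epsilon_{j-1}).
\end{equation}
Rotate the pair $(\nu_j,\nu_{j+1})$ by the angle $\lambda_j\xi_j\cdot x$ to obtain $(\nu_j',\nu_{j+1}')$. Let $u_j=u_{j-1}+w$ with $w=-\kappa\lambda_j^{-2}\nu_j'$. Then
\[dw=-\kappa\lambda_j^{-1}\big(\nu'_{j+1}\,\xi_j+O_{\lambda_j}(\epsilon_j)\big),\qquad\partial^2w=\kappa\big(\nu_j'\,\xi_j^2+O_{\lambda_j}(\epsilon_j)\big).\]
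Since $w\perp\nu_i$ for $i<j$, equations \eqref{linear} and \eqref{nested} show that the metric increases by
\[\kappa^2\lambda_j^{-2}\big(\xi_j^2+O_{\lambda_j}(\epsilon_j)\big)=\kappa^2\lambda_j^{-2}\xi_j^2+O_{\lambda_j}(\tau).\]
Projection and Gram--Schmidt change the rotated frame by $O_{\lambda_j}(\kappa/\lambda_j)$, and $\kappa/\lambda_j\leq\epsilon_j$. So \eqref{nested} holds for $u_j$. These perturbations tend to zero in $C^1$ and $\Omega$ is convex, so the lower Lipschitz bound survives. We take $u=u_m$. \qed

\section{Technical lemmata}

In Sections 4--6 we work under the hypotheses of Theorem \ref{first} (i). Let
\[z=\begin{cases}\rho(n/2)+1&\text{if }n\notin\{4,8,16\},\\ n/2&\text{if }n\in\{4,8,16\},\end{cases}\qquad m=\tfrac12n(n+1)-z-1.\]
Then $n\leq m<k$. Recall that $\rho(l)\leq l$, with equality only for $l=1,2,4,8$. Hence $z\leq n/2$ and $z\leq n-2$.

\begin{lemma}\label{clifford}
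There is a subspace $Z_0\subset\Sym$ of dimension $z$ such that $\phi^2=\frac1n|\phi|^2\Id$ for all $\phi\in Z_0$, and whose quadratic forms have a common zero in $\R^n\setminus\{0\}$.
\end{lemma}

\textsc{Proof:} for odd $n$ take the multiples of $\operatorname{diag}(1,\dots,1,-1)$. Let $n=2l$. The Hurwitz--Radon theorem provides a space of dimension $\rho(l)$ consisting of multiples of orthogonal $l\times l$ matrices. Take a subspace $\mathcal H$ of dimension $z-1<l$ and, as in \cite{ALP}, let
\[Z_0=\left\{\begin{pmatrix}t\Id&M\\M^T&-t\Id\end{pmatrix}:t\in\R,\ M\in\mathcal H\right\}.\]
Any pair of unit vectors $(x,y)$ with $x\perp\mathcal Hy$ is a common zero. \qed

\begin{lemma}[Directions]\label{directions}
There are subspaces $Z$ arbitrarily close to $Z_0$, and vectors $\xi_1,\dots,\xi_m,\omega$, such that
\begin{itemize}
\item[(i)] $\xi_1,\dots,\xi_n$ is a basis of $\R^n$ and $\omega\in\operatorname{span}(\xi_2,\dots,\xi_n)$,
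\item[(ii)] $\xi_1^2,\dots,\xi_m^2,\ \xi_1\odot\omega$ is a basis of $Z^\perp$,
\item[(iii)] $\operatorname{span}(\xi_1^2,\dots,\xi_m^2)+\xi_1\odot\R^n=\Sym$.
\end{itemize}
\end{lemma}

\textsc{Proof:} if $Z$ is close to $Z_0$, its nonzero elements are invertible. Its $z$ quadratic forms then have independent differentials away from the origin. So their nonzero real common zeros form a manifold $\mathcal C$ of dimension $n-z$, which is nonempty by Lemma \ref{clifford} and the implicit function theorem.

Choose $Z$ generic. By Bertini's theorem its complex projective zero set is a smooth complete intersection of dimension $n-1-z\geq1$. Such a variety is irreducible, and its homogeneous ideal is generated by the defining equations (cf. \cite{H}, Chapter II, Exercise 8.4). Every nonempty open piece of $\mathcal C$ is Zariski dense in the cone over it. Therefore the points of any such piece span $\R^n$, and their squares span $Z^\perp$.

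Pick $\xi_2,\dots,\xi_m\in\mathcal C$ with independent squares and with $\xi_2,\dots,\xi_n$ independent. Let $\pi:Z^\perp\to\R^2$ be the quotient by these squares. Consider the nonempty open set of $\xi\in\mathcal C$ with $\pi(\xi^2)\neq0$ and $\xi\notin\operatorname{span}(\xi_2,\dots,\xi_n)$. On it the direction of $\pi(\xi^2)$ is not locally constant. So it contains a point $\xi_1$ with a tangent vector $\omega$ for which $\pi(\xi_1^2)$ and $\pi(\xi_1\odot\omega)$ are independent. Subtracting a multiple of $\xi_1$ from $\omega$ gives (i) and (ii).

A matrix orthogonal to the left hand side of (iii) lies in $Z$, by (ii), and annihilates $\xi_1$. Hence it is zero. \qed

\medskip
Let $\mathcal P_0$ be the orthogonal projection onto $Z_0$, and let $\mathcal L$ denote the Lie derivative.

\begin{lemma}[Right inverse]\label{inverse}
Let $p>n$. There is $\eta>0$, depending only on $g$, $\Omega$, $Z_0$ and $p$, with the following property. Let $\mathcal P=O_\Lambda(1)$ be a field of projections of $\Sym$ onto $Z_0$ with $|\mathcal P-\mathcal P_0|\leq\eta$. For $K$ large there is a bounded linear map $H\mapsto X$ from $L^p(\Omega)$ to $W^{1,p}(\Omega)$ such that $\mathcal P(\mathcal L_X\bar g+H)=0$. Furthermore,
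\[\|X\|_r+\|\partial X\|_r\leq C\Lambda^{n/p}\|H\|_r,\]
where the norms on the left are taken on any fixed ball compactly contained in $\Omega$.
\end{lemma}

\textsc{Proof:} in terms of the one-form $Y=gX$ we have $\mathcal L_Xg=\mathcal SY$, where
\[(\mathcal SY)_{ij}=\partial_iY_j+\partial_jY_i-2\Gamma_{ij}^lY_l .\]
The Christoffel symbols are of class $C^1$. Let $\mathcal S^*$ be the formal Euclidean adjoint, acting on $Z_0$-valued functions $\phi$. By Lemma \ref{clifford} the principal part of $\mathcal P_0\mathcal S\mathcal S^*$ is $-\frac4n\Delta$. So this operator has index zero from $W^{2,p}\cap W^{1,p}_0$ to $L^p$.

An element $\phi$ of its kernel satisfies $\mathcal S^*\phi=0$, by integration by parts. Its extension by zero satisfies the same first order equation, and hence $|\Delta\phi|\leq C(|\phi|+|\partial\phi|)$. A vector function which satisfies such an inequality on a domain and vanishes on an open subset is zero (cf. \cite{A}). Thus the operator is invertible.

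Let $\bar{\mathcal S}$ correspond to $\bar g$. For $\eta$ small and $K$ large, $\mathcal P\bar{\mathcal S}\bar{\mathcal S}^*$ is close in norm to $\mathcal P_0\mathcal S\mathcal S^*$, so its inverse is uniformly bounded. Solve $\mathcal P\bar{\mathcal S}\bar{\mathcal S}^*\phi=-\mathcal PH$ and put $X=\bar g^{-1}\bar{\mathcal S}^*\phi$.

By Morrey's inequality $|\phi|+|\partial\phi|\leq C\|H\|_0$. Moreover, on a ball of radius $2/\Lambda$, the function $\phi$ differs from its affine Taylor polynomial by at most $C\Lambda^{n/p-2}\|H\|_0$. The system has coefficients $O_\Lambda(1)$ and principal part close to $-\frac4n\Delta$. Schauder's interior estimate, applied to the rescaled difference, gives $\|\partial^2\phi\|_r\leq C\Lambda^{n/p}\|H\|_r$. The bound on $X$ follows. \qed

\section{The resonant perturbation}\label{resonant}

Fix vectors as in Lemma \ref{directions}. A trigonometric polynomial will be a real finite sum of exponentials $e^{i\zeta\cdot x}$, not necessarily periodic.

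\begin{lemma}\label{model}
Let $\eta'>0$. There are functions $V_1,\dots,V_m,p,N_1,\dots,N_n$, a one-form $X$ and a constant matrix $\Theta$, all polynomial in a parameter $a$ with trigonometric polynomials as coefficients, such that $V_j=O_1(a)$ and, with $V_{m+1}=a^2p$,
\begin{gather}
2\sym\partial X-2\sum_{j\leq m}V_j\xi_j^2+\sum_{j\leq m+1}(dV_j)^2=\Theta+O_1(a^{20}),\label{cell}\\
\partial^2p=\sum_{j\leq n}N_j(\xi_j^2+\partial^2V_j)+a^2\,\xi_1\odot c+O_1(a^3)\label{virtual}
\end{gather}
as $a\to0$. Here $c$ is a vector valued trigonometric polynomial, independent of $a$, with $|c-\omega|\leq\eta'$.
\end{lemma}

\textsc{Proof:} use linear coordinates $(x,y_2,\dots,y_n)$ with $dx=\xi_1$ and $dy_l=\xi_l$. Subscripts $x$ and $l$ on $\psi,F,G,R,S,\varphi$ denote derivatives in $x$ and $y_l$.

\emph{Frequencies.} Let $\alpha_l,\beta_l$ be real parameters, $2\leq l\leq n$. All frequencies $\zeta$ below are integer combinations of $dx$ and of the forms $\alpha_l\,dx+\beta_l\,dy_l$. For almost every $(\alpha,\beta)$, every nontrivial combination has a nonzero $dx$ component and satisfies
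\begin{equation}\label{nonchar}
\operatorname{span}(\xi_1^2,\dots,\xi_m^2)+\zeta\odot\R^n=\Sym.
\end{equation}
Indeed, for a given combination \eqref{nonchar} fails on an algebraic set of parameters. This set is proper, as one sees by taking $\beta=0$ and using Lemma \ref{directions} (iii). We take such parameters, with all $\beta_l\neq0$. Antiderivatives are taken mode by mode.

\emph{Order $a$.} Define
\[\psi^l=\alpha_l\Re\big(e^{i\beta_ly_l}\Psi^l(x)\big),\qquad(\Psi^l)''=e^{i\alpha_lx}(1+e^{ix}),\]
and put $F^l=\psi^l_{xx}$, $F=\sum F^l$ and $G^l=-\psi^l_{ll}$. The coefficient of $a$ will be $F$ in $V_1$, $G^l$ in $V_l$, and $\sum(\psi^l_x\,dx-\psi^l_l\,dy_l)$ in $X$. For $n<j\leq m$ the function $V_j$ starts at order $a^3$. Then \eqref{cell} holds at order $a$.

\emph{Order $a^2$.} We choose the coefficient $X^{(2)}$ so that the off-diagonal entries of
\begin{equation}\label{ordertwo}
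2\sym\partial X^{(2)}+(dF)^2+\sum_l(dG^l)^2
\end{equation}
are constant. The off-diagonal terms involving two different indices $l,l'$ are $F^l_lF^{l'}_x$ in the entry $(x,y_l)$ and $F^l_lF^{l'}_{l'}$ in the entry $(y_l,y_{l'})$. Both are cancelled by the one-form
\[-\sum_{l\neq l'}\partial_x^{-1}\big(F^l_lF^{l'}_x\big)\,dy_l .\]
What remains is $F^l_xF^l_l+G^l_xG^l_l$ in the entry $(x,y_l)$. We cancel its nonconstant modes, one at a time, by a one-form in the two variables $x,y_l$.

For $j\leq n$, the coefficient of $a^2$ in $V_j$ is defined as half the $j$-th diagonal entry of \eqref{ordertwo}. Then \eqref{cell} holds at order $a^2$. For $j=1$ this coefficient has the form
\[\tilde F=\tfrac12F_x^2+\sum_l\varphi^l(x,y_l).\]

\emph{The function $p$.} Let $P=2\cos x$, $R^l=\partial_x^{-1}(P'''F^l)$ and
\[p=P+P''(aF+a^2\tilde F)-a\sum_lR^l+a^2\sum_lS^l,\]
with $S^l(x,y_l)$ to be chosen. Write $B_j=\xi_j^2+\partial^2V_j$. Differentiating twice and using $R^l_x=P'''F^l$, we get
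\[\partial^2p=(P''+aP'''F_x)B_1-a\sum_lR^l_{ll}B_l+a^2T+O_1(a^3),\]
where
\[T=2P'''\,dx\odot d\tilde F+P''''\tilde F\,dx^2-P'''F_x\,\partial^2F+\sum_l\big(R^l_{ll}\,\partial^2G^l+\partial^2S^l\big).\]
The diagonal of $T$ is absorbed in the $a^2$ coefficients of the $N_j$. The entries $(y_l,y_{l'})$ with $l\neq l'$ vanish. By the form of $\tilde F$, the entry $(x,y_l)$ equals
\[P'''\varphi^l_l+R^l_{ll}G^l_{xl}+S^l_{xl}.\]
It depends on $x$ and $y_l$ only. We choose $S^l$ to cancel all its modes which depend on $y_l$. What is left is the average of $R^l_{ll}G^l_{xl}$ in $y_l$.

As $\alpha_l\to0$ with $\beta_l$ bounded, only the mode $e^{i\alpha_lx}$ has a large antiderivative. Its coefficient is $1$ in $(\Psi^l)''$ and $i$ in $P'''(\Psi^l)''$. Consequently, uniformly in space,
\[R^l_{ll}=-\beta_l^2\cos(\alpha_lx+\beta_ly_l)+O(\alpha_l),\qquad G^l_{xl}=\beta_l^3\cos(\alpha_lx+\beta_ly_l)+O(\alpha_l).\]
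This proves \eqref{virtual} with $c=\sum_l(-\beta_l^5+O(\alpha_l))\,dy_l$. By Lemma \ref{directions} (i) we can choose the parameters so that $|c-\omega|\leq\eta'$.

\emph{Orders $a^3$ to $a^{19}$.} At each of these orders the quadratic term in \eqref{cell} involves only coefficients already chosen; $V_{m+1}$ first enters at order $a^4$. By \eqref{nonchar} we can choose the new coefficients of $X,V_1,\dots,V_m$ so as to cancel its nonconstant modes. The constant modes go into $\Theta$. These choices do not affect \eqref{virtual}. \qed

\medskip
We now fix the parameters, in the following order. From here on the function $p$ of Lemma \ref{model} appears only through $V_{m+1}$.
\begin{enumerate}
\item Take $C_0$ from Proposition \ref{initial}, and an exponent $p>n$ with $nC_0/p\leq1/10$.
\item Take $\eta$ from Lemma \ref{inverse}.
\item Apply Lemmata \ref{directions} and \ref{model}, with $Z$ so close to $Z_0$, and then $\eta'$ so small, that the following holds. Any $m+1$ matrices within $2\eta'$ of $\xi_1^2,\dots,\xi_m^2,\xi_1\odot c$ form a basis of a complement of $Z_0$, with uniformly bounded coordinate functionals, and the projection onto $Z_0$ along them is within $\eta$ of $\mathcal P_0$.
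\item Let $K$ be large and $a=K^{-1/20}$.
\end{enumerate}

\begin{proposition}\label{elliptic}
There is a smooth embedding $v$ of $\overline\Omega$ with $|v-h|\leq C/K$, $|v(x)-v(y)|\geq|x-y|/C$ and
\[dv=O_\Lambda(1),\qquad\partial^2v=O_\Lambda(\kappa),\qquad\|g-v^\sharp e\|_r\leq C\tau,\]
which has the following property. For every symmetric $H\in C^r(\overline\Omega)$ there are a normal field $N$ and a vector field $X$, depending linearly and continuously on $H$ in $L^p$, such that
\begin{equation}\label{solve}
-2N\cdot\partial^2v-\mathcal L_X\bar g=H.
\end{equation}
On any fixed ball compactly contained in $\Omega$ they satisfy
\[\|X\|_r+\|\partial X\|_r\leq CK^{1/10}\|H\|_r,\qquad\|N\|_r\leq CK^{3/10}\kappa^{-1}\|H\|_r.\]
\end{proposition}

\textsc{Proof:} apply Proposition \ref{initial} with the matrix $\Theta$ of Lemma \ref{model}. With the functions and the one-form of that lemma, set
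\[v=u+\kappa\Lambda^{-2}\sum_{j\leq m+1}V_j(\Lambda x)\nu_j+\kappa^2\Lambda^{-3}X(\Lambda x)^u.\]
Then $v-u\to0$ in $C^1$. Derivatives falling on $du$ or on the frame gain a factor $1/K$, and $\kappa/\Lambda\leq1/K$. So by \eqref{linear} and \eqref{hessian}, the difference $v^\sharp e-u^\sharp e$ equals $\kappa^2\Lambda^{-2}=K\tau$ times the left hand side of \eqref{cell}, up to $O_\Lambda(\tau)$. Since $a^{20}=1/K$, equation \eqref{metric} gives $v^\sharp e=\bar g+O_\Lambda(\tau)$. With \eqref{gbar} this bounds the metric error.

Adjust the frame to be normal to $v$, which changes it by $O_\Lambda(1/K)$. Setting $\xi_{m+1}=0$, we have
\[\kappa^{-1}\nu_j\cdot\partial^2v=\xi_j^2+(\partial^2V_j)(\Lambda x)+O_\Lambda(1/K),\qquad j\leq m+1.\]
Define $n_j=\kappa^{-1}\nu_j$ for $j\leq m$, and
\[n_{m+1}=\kappa^{-1}a^{-4}\Big(\nu_{m+1}-a^2\sum_{j\leq n}N_j(\Lambda x)\nu_j\Big).\]
These fields are $O_\Lambda(K^{1/5}/\kappa)$. By \eqref{virtual}, the matrices $n_j\cdot\partial^2v$ equal $\xi_1^2,\dots,\xi_m^2,\ \xi_1\odot c(\Lambda x)$ up to $O_\Lambda(a)$.

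Let $\mathcal P$ be the projection onto $Z_0$ along them, and let $X$ now be the vector field given by Lemma \ref{inverse}. Then $H+\mathcal L_X\bar g=\sum t_j\,n_j\cdot\partial^2v$ with $\|t_j\|_r\leq CK^{1/10}\|H\|_r$. The field $N=-\frac12\sum t_jn_j$ solves \eqref{solve}. \qed

\section{Proof of Theorem \ref{first} (i)}

We use G\"unther's identity at scale $1/\Lambda$. For $w\in C^r_c(\R^n,\R^{n+k})$ put
\begin{align*}
F_j(w)&=-(\Lambda^2-\Delta)^{-1}(\Delta w\cdot\partial_jw),\\
U_{ij}(w)&=(\Lambda^2-\Delta)^{-1}\Big(\Lambda^2\partial_iw\cdot\partial_jw+2\Delta w\cdot\partial_{ij}w-2\sum_l\partial_{il}w\cdot\partial_{jl}w\Big).
\end{align*}
Applying $\Lambda^2-\Delta$ to both sides, one checks that
\begin{equation}\label{gunther}
dw\cdot dw=2\sym\partial F(w)+U(w).
\end{equation}
By the Appendix, $\Lambda\|F(w)\|_r+\|U(w)\|_r\leq C\Lambda^2\|w\|_r^2$.

The field $X$ in \eqref{solve} may be large compared with the wavelength $1/\Lambda$. We therefore use it to reparametrize the metric instead of adding it to the embedding. Let $\Phi=\mathrm{id}+X$ and
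\[\mathcal R(X)=\Phi^*g-g-\mathcal L_X\bar g.\]
Suppose that $X$ has compact support in $\Omega$ and that $\|\partial X\|_r$ is small. The contribution of $g-\bar g$ is controlled by \eqref{gbar}. That of $\bar g$ is controlled by Taylor's formula for $t\mapsto(\mathrm{id}+tX)^*\bar g$. This gives
\[\|\mathcal R(X)\|_r\leq C\tau+C(\|X\|_r+\|\partial X\|_r)^2.\]

Fix $\chi\in C_c^\infty(\Omega)$ equal to one near $B^n$. Let $\mathcal K$ be the set of pairs $(w,X)$ supported in $\operatorname{supp}\chi$ with
\[\|w\|_r\leq K^{2/5}\tau/\kappa,\qquad\|X\|_r+\|\partial X\|_r\leq K^{1/5}\tau.\]
It is convex, and compact in $C^2$. For $(w,X)\in\mathcal K$ define
\[H=\chi\big(g-v^\sharp e+\mathcal R(X)-U(w)-2F(w)^v\cdot\partial^2v\big).\]
Let $(N,X')$ be the corresponding solution of \eqref{solve}, and put
\[\mathcal F(w,X)=\big(\chi(N-F(w)^v),\ \chi X'\big).\]

We have $\Lambda^2\|w\|_r^2\leq K^{-1/5}\tau$, $\kappa\leq\Lambda$ and $\tau\leq1/K$. Therefore $\|H\|_r\leq C\tau$ and $\|F(w)\|_r\leq C\tau/\kappa$. The norms of the two components of $\mathcal F(w,X)$ are then at most $CK^{3/10}\tau/\kappa$ and $CK^{1/10}\tau$. So $\mathcal F$ maps $\mathcal K$ into itself for $K$ large.

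If a sequence in $\mathcal K$ converges in $C^2$, the tensors $H$ converge uniformly. The images then converge in $L^p$, and hence in $C^2$ by compactness. Schauder's fixed point theorem provides a fixed point $(w,X)$.

Near $B^n$ we have $w=N-F(w)^v$ and $X=X'$. There, by \eqref{linear}, \eqref{gunther} and \eqref{solve},
\begin{align*}
(v+w)^\sharp e&=v^\sharp e-2N\cdot\partial^2v+2F(w)^v\cdot\partial^2v+U(w)\\
&=g+\mathcal R(X)+\mathcal L_X\bar g=\Phi^*g.
\end{align*}
As $K\to\infty$, both $w$ and $X$ tend to zero in the unscaled $C^1$ norm. So $\Phi$ is a $C^{r+1}$ diffeomorphism close to the identity, and $v+w$ is an embedding. The map $f=(v+w)\circ\Phi^{-1}$ is a $C^r$ isometric embedding of $(B^n,g)$, and it tends uniformly to $h$. \qed

\section{Proof of Theorem \ref{first} (ii)}

We use the following result.

\begin{theorem}[Adams, Lax, Phillips \cite{ALP}]\label{alp}
A space of real symmetric $n\times n$ matrices whose nonzero elements are all invertible has dimension at most $\rho(n/2)+1$.
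\end{theorem}

Let $(H_j,\eta_j)$ be a dense sequence in the product of the unit spheres of $\Sym$ and $\R^n$. Since $r$ is not an integer, the lacunary series
\[g=\Id+\sum_{j\geq1}4^{-jr}H_j\cos(4^j\eta_j\cdot x)\]
defines a $C^r$ metric. Suppose that $f$ is a $C^r$ map into $\R^{n+k}$, with $k<k_n$, which is isometric near a point $x_0$. We may assume that it has compact support.

Let $A$ be the normal part of $\partial^2f(x_0)$. The matrices $\sigma$ with $\sigma:A=\sum\sigma_{ij}A_{ij}=0$ form a space of dimension at least $\rho(n/2)+2$. By Theorem \ref{alp} there are a unit matrix $\sigma$ and a unit vector $\xi$ with
\[\sigma:A=0,\qquad\sigma\xi=0.\]

Call $\Psi$ a \emph{test function} if $\hat\Psi\in C_c^\infty(\{1/2<|\eta|<2\})$, and write $\Psi_\lambda=\lambda^n\Psi(\lambda\,\cdot)$. Convolution with $\Psi_\lambda$ annihilates polynomials. If $T$ has polynomial growth and is $O(|x-x_0|^t)$ near $x_0$, then $\Psi_\lambda*T(x_0)=O(\lambda^{-t})$.

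Write $f=Q+R$, where $Q$ is the Taylor polynomial of degree $\lfloor r\rfloor$ at $x_0$, and let $X_i=R\cdot\partial_iQ$. Near $x_0$,
\[g=dQ\cdot dQ+2\sym\partial X-2R\cdot\partial^2Q+dR\cdot dR.\]
With $t=\min\{r+1,2r-2\}>r$ this gives
\begin{equation}\label{taylor}
g=dQ\cdot dQ+2\sym\partial X-2R\cdot\partial^2f(x_0)+O(|x-x_0|^t).
\end{equation}
In particular $\sym\partial X$ is a polynomial plus $O(|x-x_0|^r)$. The symbol of $\sym\partial$ is injective, so $\Psi_\lambda*X(x_0)=O(\lambda^{-r-1})$ for every test function. Since $X_i=R\cdot\partial_if(x_0)+O(|x-x_0|^{r+1})$, the components of $R$ tangent at $x_0$ obey the same bound.

Let $\Pi_\eta$ be the orthogonal projection onto $\eta^\perp$. Fix a smooth $\varphi$ supported in the unit ball and equal to one near the origin. For $0<d<1/4$ define a matrix valued test function by
\[\hat\Sigma(\eta)=\varphi\Big(\frac{\eta-\xi}d\Big)\,\Pi_\eta\sigma\Pi_\eta.\]
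It is divergence free. Convolving \eqref{taylor} with $\Sigma_\lambda$ and contracting all indices, we get
\begin{equation}\label{tested}
\Sigma_\lambda*g(x_0)=-2(\Sigma:A)_\lambda*f(x_0)+o(\lambda^{-r}).
\end{equation}
The smooth function $(\Pi_\eta\sigma\Pi_\eta):A$ vanishes at $\eta=\xi$, so $\|\Sigma:A\|_{L^1}\leq Cd$. Fix a test function $\Psi$ with $\hat\Psi=1$ on $\{3/4\leq|\eta|\leq5/4\}$. Then $|\Psi_\lambda*f|\leq C\lambda^{-r}$ everywhere, and $f$ may be replaced by $\Psi_\lambda*f$ in \eqref{tested}. Hence
\[\limsup_{\lambda\to\infty}\lambda^r|\Sigma_\lambda*g(x_0)|\leq Cd,\]
with $C$ independent of $d$.

Now take $\lambda=4^j$ along a subsequence with $(H_j,\eta_j)\to(\sigma,\xi)$. Only one exponential of the series contributes, and
\[\lambda^r|\Sigma_\lambda*g(x_0)|=\tfrac12|\hat\Sigma(\eta_j):H_j|\longrightarrow\tfrac12 .\]
For $d$ small this is a contradiction. \qed

\section{The inductive step and proof of Theorem \ref{second}}\label{inductive}

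Now let $m=\frac12n(n-1)<k$. Choose $\xi_1,\dots,\xi_m\in\R^{n-1}\times\{0\}$ with independent squares. Then \eqref{nonchar} holds for every $\zeta$ whose last coordinate is nonzero.

Fix also vectors $\zeta_l$ whose squares form a basis of $\Sym$ in which $\Id$ has positive coefficients. After perturbing and rescaling them, their last coordinates are positive and distinct. For $T$ near $\Id$ we write $T=\sum a_l(T)^2\zeta_l^2$ with $a_l$ smooth and positive.

Apply Proposition \ref{initial} with $\Theta=\delta_0^2\Id$, where $\delta_0<1$ will be chosen later. Dilate source and target by $\kappa$, and write $\Lambda$ for $\Lambda/\kappa$. Then $du,\nu_j=O_\Lambda(1)$ and
\begin{equation}\label{start}
\begin{gathered}
\partial^2u=\sum_{j\leq m}\nu_j\,\xi_j^2+O_\Lambda(1/K),\qquad\Lambda^2(\bar g-u^\sharp e)=\delta_0^2\Id+O_\Lambda(1/K),\\
\|\Lambda^2(g-\bar g)\|_{r'}\leq C/K\quad\text{for finite }r'\leq r.
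\end{gathered}
\end{equation}

\begin{lemma}[Perturbation]\label{modes}
There is $c_0>0$ such that the following holds for $K$ large. Let $\Lambda\leq\mu\leq\lambda$ and $0<\theta\leq1/\lambda$. Suppose that $\partial^2v,H=O_\mu(1)$ and
\[|dv-du|+|\partial^2v-\partial^2u|\leq2c_0,\qquad|H-\Id|\leq2c_0.\]
For every integer $J\geq1$, if $\mu/\lambda$ is small enough, there is $w=O_\lambda(\theta/\lambda)$ with
\[(v+w)^\sharp e-v^\sharp e=\theta^2H+O_\lambda\big(\theta\lambda^{-1}(\mu/\lambda)^J+\theta^3\lambda\big).\]
\end{lemma}

\textsc{Proof:} let $\zeta$ be one of the vectors $\zeta_l$, $2\zeta_l$, or $\zeta_l\pm\zeta_{l'}$ with $l\neq l'$. Let $\Pi$ be the normal projection of $v$. For $Y=(X,N)$ with values in $\mathbb C^n\times\mathbb C^{n+k}$, put
\[WY=\Pi N+(i\lambda)^{-1}X^v,\quad\sigma Y=2\zeta\odot X-2\Pi N\cdot\partial^2v,\quad DY=L_v(X^v).\]
By \eqref{linear},
\[L_v(e^{i\lambda\zeta\cdot x}WY)=e^{i\lambda\zeta\cdot x}\big(\sigma Y+(i\lambda)^{-1}DY\big).\]
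By \eqref{nonchar} and \eqref{start}, $\sigma$ is uniformly onto when $c_0$ is small. So $S=\sigma^T(\sigma\sigma^T)^{-1}$ is a right inverse and is $O_\mu(1)$. Let $\mathcal T=W\sum_{j<J}(i\lambda^{-1}SD)^j$. If $Y=O_\mu(B)$, then $\mathcal TY=\Pi N+O_\mu(B\mu/\lambda)$, and a telescoping sum gives
\begin{equation}\label{parametrix}
L_v(e^{i\lambda\zeta\cdot x}\mathcal TY)=e^{i\lambda\zeta\cdot x}\big(\sigma Y+O_\mu(B(\mu/\lambda)^J)\big).
\end{equation}

\emph{Free modes.} By \eqref{start}, $\sigma(0,\nu_{m+1})$ is small. For $\zeta=\zeta_l$, project $(0,\nu_{m+1})$ onto $\ker\sigma$ and normalize. This gives a real $Y_l=(X_l,N_l)=O_\mu(1)$ with $\sigma Y_l=0$ and $|\Pi N_l|=1$. For $T=O_\mu(1)$ close to $\Id$, set
\[w_1=\sqrt2\,\theta\lambda^{-1}\sum_l\Re\big(e^{i\lambda\zeta_l\cdot x}\,\mathcal T(a_l(T)Y_l)\big).\]
By \eqref{parametrix}, $L_vw_1=O_\lambda(\theta\lambda^{-1}(\mu/\lambda)^J)$. Expanding the square,
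\[dw_1\cdot dw_1=\theta^2\Big(T+R(T)+\sum_\zeta\Re(e^{i\lambda\zeta\cdot x}F_\zeta)\Big),\]
where $\zeta$ runs over the vectors $2\zeta_l$ and $\zeta_l\pm\zeta_{l'}$, and $F_\zeta=O_\mu(1)$.

The remainder $R(T)$ is quadratic in the $a_l(T)$ and their derivatives, and each of its terms gains a factor $\mu/\lambda$. Thus $R(T)=O_\mu(\mu/\lambda)$, and $T-T'=O_\mu(B)$ implies $R(T)-R(T')=O_\mu(B\mu/\lambda)$. K\"all\'en's iteration $T_0=H$, $T_{j+1}=H-R(T_j)$ then gives $T_J+R(T_J)=H+O_\mu((\mu/\lambda)^J)$. We take $T=T_J$.

\emph{Forced modes.} Let
\[w_2=-\theta^2\sum_\zeta\Re\big(e^{i\lambda\zeta\cdot x}\,\mathcal TSF_\zeta\big)=O_\lambda(\theta^2).\]
By \eqref{parametrix}, $L_vw_2$ cancels the oscillating sum up to $O_\lambda(\theta^2(\mu/\lambda)^J)$. The quadratic terms containing $dw_2$ are $O_\lambda(\theta^3\lambda)$. So $w=w_1+w_2$ has the required properties. \qed

\medskip
Fix $\gamma_0>1$ with $r'<1+\gamma_0<1+r/2$. Choose $b>1$ with $2\gamma_0b^6\leq r$ and $2b^5\leq3-1/\gamma_0$, and put $\beta=\frac12(1-1/\gamma_0)$. For any $\gamma\geq\gamma_0$ with $2\gamma b^6\leq r$, fix an integer
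\[J\geq\max\{3\gamma b^2/(b-1),\ 2\gamma b^6\}.\]
For a smooth map $f$ write
\[E(f)=\Lambda^2(g-f^\sharp e),\qquad\mathcal N_j(f)=\|\partial^2f\|_j+\|\Lambda^2(\bar g-f^\sharp e)\|_j.\]
We call $(f,\delta)$ \emph{$\gamma$-admissible} if, with $t=\delta^{-1/(\gamma b^2)}$,
\[|df-du|+|\partial^2f-\partial^2u|\leq c_0-\delta^\beta,\quad|E(f)-\delta^2\Id|\leq c_0\delta^2,\quad\mathcal N_J(f)\leq t^J.\]

\begin{proposition}\label{step}
Let $(f,\delta)$ be $\gamma$-admissible, with $\delta$ small enough depending on $\gamma$. There is a smooth $w$ such that $(f+w,\delta^{b^4})$ is $\gamma$-admissible, on a ball whose radius is smaller by $t^{-b}$. For all $j\geq0$,
\begin{equation}\label{growth}
\|w\|_j\leq C_j\Lambda^{-2}\delta^{1-(j-1)/\gamma},\qquad\mathcal N_j(f+w)\leq C_j\big(\mathcal N_j(f)+t^{b^2j}\big).
\end{equation}
\end{proposition}

\textsc{Proof:} put $\delta_+=\delta^{b^4}$, $\mu=\Lambda t^b$, $\lambda=\Lambda t^{b^2}$ and $\theta=\delta/\Lambda$. With the mollifier $S_\mu$ of the Appendix, let
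\[v=S_\mu f,\qquad H=\delta^{-2}\big(S_\mu E(f)-\delta_+^2\Id\big).\]
We have $t^{-(b-1)J}\leq\delta^3$ and $(\Lambda/\mu)^{2\gamma b^6}=\delta^{2b^5}$. So admissibility and the last bound in \eqref{start} give
\[\Lambda|df-dv|+|\partial^2f-\partial^2v|\leq C\delta^3,\qquad|E(f)-S_\mu E(f)|\leq C\delta^{2b^5}.\]
Also $\partial^2v,H=O_\mu(1)$. Hence Lemma \ref{modes} applies, and it gives $w$ satisfying the first bound in \eqref{growth}. The first two derivatives of $w$ are at most $C\delta^{2\beta}\leq\delta^\beta-\delta_+^\beta$. This is the first admissibility condition.

Next,
\begin{equation}\label{split}
(f+w)^\sharp e-f^\sharp e=\big((v+w)^\sharp e-v^\sharp e\big)+2\sym\big(d(f-v)\cdot dw\big).
\end{equation}
Therefore
\[|E(f+w)-\delta_+^2\Id|\leq C\big(\delta^{2b^5}+\delta^3+\delta^{3-1/\gamma}\big)\leq c_0\delta_+^2,\]
which is the second condition.

After multiplication by $\Lambda^2$, the first term on the right of \eqref{split} is $O_\lambda(1)$. For the second term we use the product estimate, with
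\[\Lambda\|d(f-v)\|_j\leq C_j\|\partial^2f\|_j,\qquad\Lambda\|dw\|_j\leq C_jt^{b^2j}.\]
This proves the second bound in \eqref{growth}. For $j=J$ it gives $\mathcal N_J(f+w)\leq Ct^{b^2J}\leq t^{b^4J}$, which is the third condition. \qed

\medskip
\textsc{End of the proof of Theorem \ref{second}:} choose $\delta_0$ small and then $K$ large. By \eqref{start}, $(u,\delta_0)$ is $\gamma_0$-admissible. We iterate Proposition \ref{step}. The total loss of radius is less than one, so the domains keep containing the dilated ball $B^n$. By \eqref{growth} and interpolation, the maps converge in $C^{r'}\cap C^2$ to an isometric map $f$ with $\|f-u\|_1\leq\Lambda^{-2}$. After undoing the dilation, $f-u$ tends to zero in $C^1$ as $K\to\infty$. So $f$ is an embedding close to $h$.

Suppose finally that $r=\infty$. Along an iteration with $\gamma$ fixed, the numbers $t_i$ grow faster than any exponential. Hence \eqref{growth} gives $\mathcal N_j(f_{i+1})\leq C_jt_i^{b^2j}$ for each $j\geq1$, with $C_j$ independent of $i$. Admissibility for the exponent $b\gamma$ only asks that $\mathcal N_{J'}(f_{i+1})\leq t_i^{b^3J'}$ for some fixed $J'$. It therefore holds for all large $i$.

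We may thus pass successively to the exponents $\gamma_l=b^l\gamma_0$. We make the $l$-th switch so late that the corrections made with exponent $\gamma_l$ satisfy $\sum\|w\|_{\gamma_l}\leq2^{-l}\Lambda^{-2}$. The limit is then smooth, and the rest of the argument is unchanged. \qed

\section{Appendix: H\"older norms and mollification}

The following facts are standard for $\Lambda=1$ and follow in general by rescaling. On balls of radius at least $1/\Lambda$,
\[\|TT'\|_r\leq C\big(\|T\|_r\|T'\|_0+\|T\|_0\|T'\|_r\big).\]
If $\|\partial\Phi\|_r$ is bounded, then $\|T\circ\Phi\|_r\leq C\|T\|_r$. On $\R^n$, for non-integer $r>2$,
\[\|(\Lambda^2-\Delta)^{-1}T\|_r\leq C\Lambda^{-2}\|T\|_{r-2}.\]

Given $J$, let $S_\mu$ be the convolution at scale $1/\mu$ with a smooth kernel of unit mass, supported in the unit ball, whose moments of orders $1,\dots,J$ vanish. It shrinks the domain by $1/\mu$, and $S_\mu T=O_\mu(\|T\|_0)$. For $\mu\geq\Lambda$ and $r'\leq J$, Taylor's formula gives
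\begin{gather*}
\|T-S_\mu T\|_0\leq C(\Lambda/\mu)^{r'}\|T\|_{r'},\qquad\Lambda\|T-S_\mu T\|_0\leq C(\Lambda/\mu)^J\|\partial T\|_J,\\
\Lambda\|T-S_\mu T\|_j\leq C_j\|\partial T\|_j.
\end{gather*}

\end{document}
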